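\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\begin{document}

\title[Critical attractive random fields]{Critical attractive random fields:\\ optimal finitary codings and boundary influence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the best possible tail for the radius of a finitary coding of the critical planar Ising model. Every coding, from any i.i.d.\ source, has radius larger than $n$ with probability at least $cn^{-1/8}$. Conversely, the tail $Cn^{-1/8}$ is attained from every finite alphabet i.i.d.\ source whose entropy exceeds that of the model. The construction applies to any attractive nearest neighbor field on $\Z^d$, and turns a power law bound on the influence of the boundary into the same bound on the coding radius. We also show that such a field has a coding with a power law tail only if the influence of the boundary decays as a power.
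\end{abstract}

\maketitle

\section{Introduction}

A finitary coding produces a random field from an i.i.d.\ source, in a translation equivariant way, so that each output symbol is decided by the source in a finite random window. The radius $R$ of this window measures how local the sampling is, and the entropy of the source measures how much randomness it consumes. This article asks how small both can be at a critical point.

Van den Berg and Steif \cite{BS} proved that the Ising model has a finitary coding exactly when its Gibbs measure is unique. They obtained exponential tails above the critical temperature and showed that $\E[R^d]=\infty$ at criticality. They also asked whether the critical model can be coded from a finite alphabet. Harel and Spinka \cite{HS} extended their construction to monotone models of infinite range. For the critical planar model, Spinka \cite{Sp} obtained a coding whose tail is bounded by an unspecified power, from a source with infinite alphabet. Meyerovitch and Spinka \cite{MS} answered the question on finite alphabets, with a source of nearly minimal entropy but with no bound on $R$. More recently, Chazottes, Gallo and Takahashi \cite{CGT} related the moments of $R$ to Gaussian concentration, and Faipeur \cite{F} obtained polynomial tails for long range Ising models. As for lower bounds, the tail of $R$ dominates the two-point function up to constants, which gives $\P(R>n)\ge cn^{-1/4}$ in the critical planar case. These works leave open what the optimal tail is, and whether any power law can be achieved at criticality from a finite alphabet.

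We answer both questions in the plane. The optimal tail is of order exactly $n^{-1/8}$, and it is attained from every finite alphabet source with more entropy than the model. Thus the two costs can be optimized simultaneously. The upper bound is a case of a theorem on attractive fields in any dimension. We do not identify the optimal exponent of the critical Ising model for $d\ge3$.

The upper bound comes from a coupling-from-the-past algorithm \cite{PW,BS} in which time runs from large scales to small ones. Block updates on growing scales were used in \cite{Sp}. Here we combine them with the censoring argument of Peres and Winkler \cite{PeW}, so that nothing is lost in the exponent. To save entropy, the algorithm stores the field only on the boundaries of the blocks. It also replaces the monotone coupling, which is too expensive to generate, by an exact sampler that is monotone with high probability. The lower bound compares the fluctuations of the magnetization on two scales.

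Section \ref{sec:def} contains the definitions and the main example, and Section \ref{sec:results} the statements. The algorithm is described in Section \ref{sec:sampler}. All proofs are in Section \ref{sec:proof}.

\section{Notation, standard definitions, and examples}\label{sec:def}

\noindent{\bf Notation.}
Fix $d\ge2$. We write $|x|$ for the Euclidean norm, $B_n=[-n,n]^d\cap\Z^d$ and $B_n(x)=x+B_n$. The word \emph{ball} refers to Euclidean balls. Unless stated otherwise, sets of sites are listed, and ties are broken, in lexicographic order, which is translation invariant. The alphabet $A$ is a set of $s\ge2$ integers, and $w=\max A-\min A$. Configurations are ordered coordinatewise, and $\top$ and $\bot$ are the largest and the smallest ones. Entropy $H$ is measured in nats.

\medskip
\noindent{\bf Attractive specifications.}
Given real functions $a$ on $A$ and $J_1,\dots,J_d$ on $A^2$, a finite set $V\subset\Z^d$ and a configuration $\tau$ outside $V$, let
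\[
\gamma_V(\sigma|\tau)\propto\exp\Big\{\sum_{x\in V}a(\sigma_x)+\sum_{i=1}^d\ \sum_{x:\{x,x+e_i\}\cap V\ne\emptyset}J_i(\sigma_x,\sigma_{x+e_i})\Big\},
\]
where $\sigma=\tau$ outside $V$. We call $\gamma$ a \emph{specification}, and write $\gamma_V(f|\tau)$ for the mean of a function $f$. A \emph{Gibbs measure} is a law with these conditional probabilities. If a Gibbs measure $\mu$ is translation invariant, $h(\mu)$ denotes its entropy per site. The specification is \emph{attractive} if $\gamma_V(\cdot|\tau)$ is stochastically increasing in $\tau$ for every $V$. Its \emph{boundary influence} is then
\[
\varphi(n)=\gamma_{B_n}(\sigma_0|\top)-\gamma_{B_n}(\sigma_0|\bot).
\]
The mean $\gamma_V(\sigma_x|\top)$ decreases when $V\ni x$ grows, and $\gamma_V(\sigma_x|\bot)$ increases. The Gibbs measure is unique if and only if $\varphi(n)\to0$.

\medskip
\noindent{\bf The quantile coupling.}
Let $\gamma$ be attractive, $T\subset V$ and $u\in[0,1)^T$. Define $F(\tau,u)\in A^T$ one site at a time. The value at $t\in T$ is the least $b\in A$ such that $u_t$ is smaller than the probability of $\{\sigma_t\le b\}$ under $\gamma_V(\cdot|\tau)$, conditioned on the values already chosen. The map $F$ is nondecreasing in $\tau$ and in $u$. If $U$ is uniform, $F(\tau,U)$ has the law of $\sigma_T$ under $\gamma_V(\cdot|\tau)$. By Harris' inequality, increasing functions are therefore positively correlated under $\gamma_V(\cdot|\tau)$.

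\medskip
\noindent{\bf Codings.}
A \emph{coding} of $\mu$ from an i.i.d.\ field $Y=(Y_x)_{x\in\Z^d}$ is a measurable, translation equivariant map $\Phi$ such that $X=\Phi(Y)$ has law $\mu$. A discrete random variable is \emph{determined} by $Y$ on $B_n$ at those outcomes where its conditional law given $Y_{B_n}$ is a point mass. The \emph{coding radius} $R_x$ is the least $n$ such that $X_x$ is determined by $Y$ on $B_n(x)$, and $R=R_0$. The coding is \emph{finitary} if $R<\infty$ a.s.

\medskip
\noindent{\bf The critical planar Ising model.}
Take $d=2$, $A=\{-1,+1\}$, $a=0$ and $J_i(b,b')=\beta_c bb'$, where $\beta_c=\frac12\log(1+\sqrt2)$. This specification is attractive and has a unique Gibbs measure $\mu_c$. We use the following known estimates \cite{Wu,CHI}, in which $\asymp$ means equality up to constant factors:
\begin{equation}\label{eq:ising}
\varphi(n)\asymp n^{-1/8},\qquad \mu_c(\sigma_0\sigma_x)\asymp(1+|x|)^{-1/4}.
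\end{equation}
We also use Lebowitz' inequality \cite{L}, which gives $\mu_c(S^4)\le3\mu_c(S^2)^2$ for every finite sum of spins $S$.

\section{Main results}\label{sec:results}

\begin{theo}\label{theo:ising}
Let $\mu_c$ be the critical planar Ising measure.
\begin{enumerate}
\item For every finite alphabet i.i.d.\ field $Y$ with $H(Y_0)>h(\mu_c)$, there are a coding of $\mu_c$ from $Y$ and a constant $C$ such that $\P(R>n)\le Cn^{-1/8}$ for all $n\ge1$.
\item There is $c>0$ such that every coding of $\mu_c$, from any i.i.d.\ field, satisfies $\P(R>n)\ge cn^{-1/8}$ for all $n\ge1$.
\end{enumerate}
\end{theo}

In particular, $\mu_c$ has a coding with $\E[R^p]<\infty$ if and only if $p<1/8$. The condition on the source cannot be relaxed beyond the case of equality, since a coding does not increase entropy. We do not treat that case.

The two parts of Theorem \ref{theo:ising} come from the next two theorems.

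\begin{theo}\label{theo:upper}
Let $\gamma$ be an attractive specification on $\Z^d$ with $\varphi(n)=O(n^{-\alpha})$ for some $\alpha>0$, and let $\mu$ be its Gibbs measure. For every finite alphabet i.i.d.\ field $Y$ with $H(Y_0)>h(\mu)$, there is a coding of $\mu$ from $Y$ with $\P(R>n)=O(n^{-\alpha})$.
\end{theo}

The lower bound needs neither attractiveness nor the Gibbs property.

\begin{theo}\label{theo:lower}
Let $X$ be an $A$-valued field obtained by a coding from an i.i.d.\ field, and let $S_n=\sum_{x\in[0,n)^d}(X_x-\E X_0)$. For all integers $r,K\ge1$,
\[
w\,(Kr)^d\,\P(R>r)\ \ge\ \E|S_{Kr}|-(5K)^{d/2}\,\E[S_r^2]^{1/2}.
\]
\end{theo}

Theorem \ref{theo:upper} has a converse, which is a quantitative form of the fact that a phase transition rules out finitary codings \cite{BS}.

\begin{theo}\label{theo:converse}
Let $\gamma$ be attractive. There is $C=C(\gamma)$ such that every coding of a translation invariant Gibbs measure from an i.i.d.\ field satisfies
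\[
\varphi(2n)\le 2w\,\P(R>r)+C\sqrt{r^d/n}\qquad\text{for all integers }n,r\ge1 .
\]
\end{theo}

If $\P(R>r)=O(r^{-p})$, the choice $r=\lceil n^{1/(d+2p)}\rceil$ gives $\varphi(n)=O(n^{-p/(d+2p)})$. Together with Theorem \ref{theo:upper}, this yields a characterization.

\begin{coro}
Let $\mu$ be a translation invariant Gibbs measure of an attractive specification. The following are equivalent.
\begin{enumerate}
\item The boundary influence is bounded by a negative power of $n$.
\item The measure $\mu$ has a coding with a power law tail from some i.i.d.\ field.
\item It has such a coding from every finite alphabet i.i.d.\ field with entropy larger than $h(\mu)$.
\end{enumerate}
\end{coro}

\section{The Coarse-to-Fine Sampler}\label{sec:sampler}

Let $\gamma$ and $\alpha$ be as in Theorem \ref{theo:upper}. Let $r_0$ be a large multiple of $8d$, to be fixed later, and let $r_k=100^kr_0$. The constant $C_0$, which may change from line to line, never depends on $r_0$. Other constants may depend on it.

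\medskip
\noindent{\bf Nets and cells.}
The sampler uses a sequence of \emph{nets} $N_0\supset N_1\supset\cdots$. Here $N_k$ is a maximal subset of $N_{k-1}$ whose points are at mutual distances greater than $r_k$, with $N_{-1}=\Z^d$. Every site is within $2r_k$ of $N_k$. Assigning each site to its nearest point in $N_k$ gives the Voronoi partition $\mathcal V_k$.

Let $M=(48d+1)^d$ and $\rho_k=r_k/(8d)$. We define one partition $\mathcal P_j$ for each \emph{step} $j\ge0$. Put $\mathcal P_0=\mathcal V_0$. For $k\ge0$, let $\mathcal P_{kM+1},\dots,\mathcal P_{(k+1)M}$ be the translates of $\mathcal V_k$ by the $M$ vectors of $\rho_k\Z^d\cap B_{3r_k}$. These $M$ steps and their cells have \emph{level} $k$. Step $0$ has level $0$, and $k(j)$ denotes the level of step $j$.

Let $\Sigma_j$ be the set of sites with a neighbor in a different cell of $\mathcal P_j$, and let $\Sigma_{-1}=\Z^d$. For a cell $D\in\mathcal P_j$, put
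\[
I_D=D\cap\Sigma_j,\qquad D^\circ=D\setminus\Sigma_j,\qquad T_D=D^\circ\cap\Sigma_{j-1}.
\]
All neighbors of $D^\circ$ lie in $D$, so $\gamma_{D^\circ}(\cdot|\tau)$ depends only on $\tau$ restricted to $I_D$. We need three geometric facts.
\begin{itemize}
\item[(G1)] A cell of level $k$ contains all sites within $r_k/2$ of its center, and it has diameter at most $4r_k$.
\item[(G2)] Let $1\le t\le r_k$, and fix a partition of level $k$. A ball of radius $400r_k$ contains at most $C_0tr_k^{d-1}$ sites that are within distance $t$ of a cell other than their own. Hence $|I_D|+|T_D|\le C_0r_{k(j)}^{d-1}$ for $D\in\mathcal P_j$ and $j\ge1$.
\item[(G3)] For every $y$ and $k$, one of the steps $kM+1,\dots,(k+1)M$ has a cell $D$ with $B_{\rho_k}(y)\subset D^\circ$.
\end{itemize}
The first is immediate. For (G2), such a site is within $t$ of the bisector of two centers, and only boundedly many centers are relevant. For (G3), take $z\in N_k$ within $2r_k$ of $y$, and a translation vector $v$ with $|y-z-v|\le r_k/16$. Then $B_{\rho_k}(y)$ lies within $3r_k/16$ of $z+v$.

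\medskip
\noindent{\bf Update maps.}
Each cell $D$ of each step carries a random map $G_D:A^{I_D}\to A^{T_D}$. Given the nets, these maps are independent. For every $\tau$, the value $G_D(\tau)$ will have the law of $\sigma_{T_D}$ under $\gamma_{D^\circ}(\cdot|\tau)$.

At step $0$ we have $T_D=D^\circ$. We take one uniform variable $V_D$, and let $G_D(\tau)$ be the $V_D$-quantile of $\gamma_{D^\circ}(\cdot|\tau)$. The linear order on $A^{D^\circ}$ used here is specified in the proof of Lemma \ref{lem:size}.

At a step $j\ge1$, let $F_D$ be the quantile coupling for $T_D\subset D^\circ$, and put $b=\lceil(2d+\alpha)\log_2r_{k(j)}\rceil$. Take independent uniform variables $U_D\in[0,1)^{T_D}$ and $V_D\in[0,1)$. Let $\Delta_D$ be the dyadic cube of side $2^{-b}$ that contains $U_D$. We define $G_D(\tau)$ as the $V_D$-quantile, in lexicographic order, of the conditional law of $F_D(\tau,U_D)$ given $\Delta_D$. It has the required law, and it equals $F_D(\tau,u)$ for some $u\in\Delta_D$.

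Call $\tau$ \emph{clean} if $F_D(\tau,\cdot)$ is constant on $\Delta_D$. When $F_D(\tau,U_D)$ is computed, each coordinate of $U_D$ is compared with $s$ thresholds that depend only on the earlier coordinates. If no coordinate shares its dyadic interval with one of its thresholds, then $\tau$ is clean. So, for each fixed $\tau$,
\begin{equation}\label{eq:clean}
\P(\tau\text{ is not clean})\le s|T_D|2^{-b}\le C_0\,r_{k(j)}^{-d-1-\alpha}.
\end{equation}
Since $F_D$ is monotone, whenever $\tau^-\le\tau\le\tau^+$ and both $\tau^-$ and $\tau^+$ are clean,
\begin{equation}\label{eq:sandwich}
F_D(\tau^-,U_D)\le G_D(\tau)\le F_D(\tau^+,U_D).
\end{equation}

\medskip
\noindent{\bf The algorithm.}
Step $j$ defines a map $\Psi_j:A^{\Sigma_j}\to A^{\Sigma_{j-1}}$. It keeps the values on $\Sigma_j\cap\Sigma_{j-1}$, and writes $G_D(\sigma_{I_D})$ on $T_D$ for each $D\in\mathcal P_j$. In law, it resamples everything outside $\Sigma_j$ and then forgets everything outside $\Sigma_{j-1}$.

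\medskip
\begin{quote}
{\bf Coarse-to-Fine Sampler at the site $x$.}
\begin{enumerate}
\item Set $k=0$.
\item Form the function $\sigma\mapsto[\Psi_0\circ\Psi_1\circ\dots\circ\Psi_{(k+1)M}(\sigma)]_x$.
\item If it is not constant, increase $k$ by one and return to (2).
\item Otherwise, return $\theta_x=k$, and return the constant as $X_x$.
\end{enumerate}
\end{quote}
\medskip

Only finitely many cells are involved. Put $\varrho_{-1}=0$ and $\varrho_j=\varrho_{j-1}+4r_{k(j)}$, so that $\varrho_j\le C_0r_{k(j)}$. The \emph{cone} of $x$ consists, at step $j$, of the cells that contain a site within $\varrho_{j-1}$ of $x$. These cells lie within $\varrho_j$ of $x$, and there are at most $C_0$ of them. The function in (2) depends only on the maps of the cone. Once it is constant, it keeps the same constant value for all larger $k$.

\section{Proof of the results}\label{sec:proof}

\subsection{Proof of Theorem \ref{theo:upper}}

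We first bound the level at which the sampler stops. We then show that the update maps have little entropy, and that the nets and the maps can be read locally from the source.

\begin{lemma}\label{lem:stop}
For every sequence of nets, $\P(\theta_x>k)\le Cr_k^{-\alpha}$, where $C$ does not depend on the nets. The field $X$ has law $\mu$.
\end{lemma}

\begin{proof}
Let $J=(k+1)M$. We run an auxiliary pair $\sigma^-\le\sigma^+$ through the steps $J,J-1,\dots,1$, starting from $\bot$ and $\top$ on $\Sigma_J$. In a cell $D$, let $\tau^-\le\tau^+$ be the two inputs on $I_D$. If $\tau^-=\tau^+$, both configurations receive $G_D(\tau^+)$. Otherwise they receive $F_D(\tau^-,U_D)$ and $F_D(\tau^+,U_D)$. The inputs are independent of $(U_D,V_D)$. Hence each of $\sigma^\pm$ has the law of the chain that resamples every $D^\circ$ according to $\gamma$, observed on the sets $\Sigma_j$.

We claim that, after the steps of level $k$ have been completed,
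\begin{equation}\label{eq:gap}
\P(\sigma^+_y\ne\sigma^-_y)\le\varphi(\rho_k)\qquad\text{for }y\in\Sigma_j,\quad 0\le j\le kM.
\end{equation}
We use the argument of \cite{PeW}. The law of $\sigma^+_y$ depends on finitely many block updates, among which we include, at each step, the cell containing $y$. Keep only these updates, and choose a box $\Lambda$ containing all their cells. Put $\pi=\gamma_\Lambda(\cdot|\top)$, and let $P_V$ be the operator $f\mapsto\gamma_V(f|\cdot)$. The initial law, which is the point mass at $\top$, has an increasing density with respect to $\pi$. An update of $V$ replaces a density $g$ by $P_Vg$, which is increasing if $g$ is. If $f$ is also increasing, positive correlation gives
\[
\pi(f\,P_Vg)=\pi(P_Vf\,P_Vg)\le\pi(fg).
\]
So no update increases the mean of $\sigma_y$. By (G3), some update of level $k$ resamples a set containing $B_{\rho_k}(y)$. From then on the mean is at most $\gamma_{B_{\rho_k}}(\sigma_0|\top)$. The symmetric bound holds for $\sigma^-$. As the spins are integers and $\sigma^-\le\sigma^+$, this proves \eqref{eq:gap}.

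Call a cell of a step $j\ge1$ \emph{bad} if its two inputs differ and one of them is not clean. Call a cell of step $0$ bad if its two inputs differ. Suppose that no cell of the cone of $x$, up to step $J$, is bad. Start the maps $\Psi_J,\Psi_{J-1},\dots$ from an arbitrary $\sigma$. By downward induction on $j$, the configuration obtained on $\Sigma_j$ lies between $\sigma^-$ and $\sigma^+$ at all sites within $\varrho_j$ of $x$. Indeed, in a cell with $\tau^-=\tau^+$ all three inputs, and so all three outputs, coincide. In any other cell of the cone, \eqref{eq:sandwich} applies. Thus the input of the step $0$ cell containing $x$ does not depend on $\sigma$, and $\theta_x\le k$.

By \eqref{eq:clean}, a cell of a step $j>kM$ is bad with probability at most $Cr_k^{-\alpha}$. Now take a cell of a step $j\ge1$ of level $i<k$. By (G2) and \eqref{eq:gap}, its inputs differ with probability at most $Cr_i^{d-1}\varphi(\rho_k)$. The inputs are independent of $U_D$, so \eqref{eq:clean} shows that the cell is bad with probability at most $Cr_i^{-2}\varphi(\rho_k)$. A cell of step $0$ is bad with probability at most $C\varphi(\rho_k)$. The cone has boundedly many cells at each level, so
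\[
\P(\theta_x>k)\le Cr_k^{-\alpha}+C\varphi(\rho_k)\Big(1+\sum_{i\ge0}r_i^{-2}\Big)\le Cr_k^{-\alpha}.
\]

Finally, apply $\Psi_0\circ\dots\circ\Psi_J$ to an independent sample of $\mu$ restricted to $\Sigma_J$. Each $\Psi_j$ sends the marginal of $\mu$ on $\Sigma_j$ to its marginal on $\Sigma_{j-1}$, so the result has law $\mu$. It agrees with $X$ wherever $\theta_x\le k$. Letting $k\to\infty$ proves the last assertion.
\end{proof}

\begin{lemma}\label{lem:size}
For a cell $D$ of a step $j\ge1$ of level $k$, the logarithm of the number of possible maps $G_D$ is at most $C_0r_k^{d-1}\log r_k$. Given $\delta>0$, if $r_0$ is large enough, the orders at step $0$ can be chosen in a translation equivariant way so that $H(G_D)\le(h(\mu)+\delta/2)|D|$ for every $D\in\mathcal P_0$.
\end{lemma}

\begin{proof}
For $j\ge1$ there are $2^{b|T_D|}$ choices of $\Delta_D$. Given $\Delta_D$, the map $G_D$ depends only on the position of $V_D$ among at most $s^{|I_D|+|T_D|}$ thresholds. The first claim follows from (G2).

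For step $0$, write $h=h(\mu)$ and fix $\epsilon\in(0,1)$. Choose $\ell$ such that the marginal $q$ of $\mu$ on a cube of side $\ell$ has entropy at most $(h+\epsilon)\ell^d$. Tile $\Z^d$ by such cubes, starting from the first site of $D$. For $\omega\in A^{D^\circ}$, let
\[
L(\omega)=-\sum_{Q\subset D^\circ}\log q(\omega_Q)+N\log s,
\]
where the sum is over tiles, and $N$ counts the sites of $D^\circ$ that are not in these tiles. Then $\sum_\omega e^{-L(\omega)}=1$. So the set $\mathcal T=\{L\le(h+2\epsilon)|D|\}$ has at most $e^{(h+2\epsilon)|D|}$ elements.

Suppose that $Q+B_t\subset D^\circ$. Given any configuration outside $Q+B_t$, the law of $\omega_Q$ is within $\ell^d\varphi(t)$ of $q$ in total variation. This follows by coupling it, and $q$, between the laws with boundary conditions $\bot$ and $\top$. Consequently, the term of $L$ indexed by $Q$ has mean $H(q)+O(\varphi(t))$. Its covariance with any term whose tile avoids $Q+B_t$ is $O(\varphi(t))$. By (G1) and (G2), for fixed $t$ these tiles $Q$ cover all but $o(|D|)$ sites of $D$ as $r_0\to\infty$. Let $r_0\to\infty$ and then $t\to\infty$. Under $\gamma_{D^\circ}(\cdot|\tau)$, uniformly in $D$ and $\tau$, we obtain
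\[
\E L\le(h+\epsilon+o(1))|D|,\qquad \operatorname{Var}L=o(|D|^2).
\]
By Chebyshev's inequality, $\gamma_{D^\circ}(\mathcal T|\tau)\ge1-\epsilon$ for all $\tau$, once $r_0$ is large.

Order $A^{D^\circ}$ by listing $\mathcal T$ first. On $\{V_D<1-\epsilon\}$, the map $G_D$ takes at most $s^{|I_D|}|\mathcal T|$ values. It takes at most $s^{|D|}$ values in all. Therefore
\[
H(G_D)\le\log2+|I_D|\log s+(h+2\epsilon)|D|+\epsilon|D|\log s .
\]
Since $|I_D|=o(|D|)$, it suffices to take $\epsilon$ small and then $r_0$ large.
\end{proof}

We now turn to the source. We use two published results.

\begin{itemize}
\item \emph{Change of source} (Harvey, Holroyd, Peres and Romik \cite{HHPR}). A finite alphabet i.i.d.\ process on $\Z$ codes any finite alphabet i.i.d.\ process of strictly smaller entropy, with a coding radius that has exponential tails.
\item \emph{The interval algorithm} (Han and Hoshi \cite{HH}). Let $Z_1,Z_2,\dots$ be i.i.d.\ on a finite alphabet, with largest atom $p<1$. Any finitely valued random variable $G$ can be generated exactly by reading these symbols up to a stopping time $\nu$, with
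\begin{equation}\label{eq:interval}
\E\nu\le\frac{H(G)+C_Z}{H(Z_1)},\qquad \P(\nu>t)\le|\operatorname{supp}G|\,p^{t}\quad(t=0,1,\dots),
\end{equation}
where $C_Z$ depends only on the law of $Z_1$. The tail bound holds because the first $t$ symbols select an interval of length at most $p^t$, and the algorithm continues only if this interval contains a threshold of $G$.
\end{itemize}

Let $\delta=(H(Y_0)-h(\mu))/2$. Let $Z,W,W'$ be independent finite alphabet i.i.d.\ fields, where $H(Z_0)=h(\mu)+\delta$, and $W_0,W'_0$ are nonconstant bits of entropy less than $\delta/2$. Applying \cite{HHPR} on each line parallel to $e_1$ codes $(Z,W,W')$ from $Y$ with exponential tails. Suppose that we code $\mu$ from $(Z,W,W')$ with radius $R'$. The radius of the composition then satisfies
\[
\P(R>2n)\le\P(R'>n)+C|B_n|e^{-cn}.
\]
So we may take $(Z,W,W')$ as the source. The fields $W$ and $W'$ will give the nets, and $Z$ will give the maps.

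Any sequence of nets has a tree structure. A \emph{node} of level $k$ is a pair $(z,k)$ with $z\in N_k$. Its parent is the nearest node of level $k+1$, and the parent of a site is the nearest node of level $0$. The \emph{pool} $Q_{z,k}$ is the set of sites descending from $(z,k)$. The pools of level $0$ are the cells of $\mathcal P_0$. A site is within $2r_k$ of its ancestor of level $k$. Since $2r_{k-1}+r_k/4<r_k/2$, the pool $Q_{z,k}$ contains all sites within $r_k/4$ of $z$. Hence, for $i\le k$,
\begin{equation}\label{eq:count}
\#\{\text{nodes of level $i$ at or below }(z,k)\}\le C_0\,|Q_{z,k}|\,r_i^{-d}.
\end{equation}

The next lemma builds the nets greedily. Finitary nets were studied in \cite{HSW}. What we need here is a source of small entropy, and a bound that is uniform in the scale.

\begin{lemma}\label{lem:nets}
If $r_0$ is large enough, the nets can be defined as equivariant functions of $(W,W')$ with the following property. For every $p>0$ there is $C_p$ such that, for all $n\ge1$ and $k\ge0$, the restrictions of $N_0,\dots,N_k$ to $B_{n/2}$ are determined by $(W,W')$ on $B_n$ with probability at least $1-C_p(r_k/n)^p$.
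\end{lemma}

\begin{proof}
We put a total order on $N_{i-1}$. A point belongs to $N_i$ if and only if no smaller point within distance $r_i$ belongs to $N_i$. A \emph{descending path} is a decreasing sequence in $N_{i-1}$ with steps of length at most $r_i$. If there is no infinite descending path, the rule defines a net. The status of a point is decided by the descending paths that start from it. Let $\kappa<1$ bound the atoms of $W_0$ and $W'_0$.

\emph{The first net.} Order the sites by the lexicographic order of the words $(W_{x+te_1})_{t\ge0}$. Two given sites have the same prefix of length $m$ with probability at most $\kappa^m$, as one sees by revealing the symbols from left to right. Given a large $g\le n$, put $m=\lfloor g^{1/(2d+2)}\rfloor$. Outside an event of probability $Cn^{2d}\kappa^m$, all these prefixes in $B_{2n}$ are distinct.

Consider a descending path that starts at $x_1\in B_n$, stopped when it reaches distance $g/2$. Let $x_{l+1}$ be its first point after its last visit to $B_m(x_l)$. This gives at least $u=\lceil cg/m\rceil$ points, whose prefixes occupy disjoint sets of sites. For a given $x_1$, there are at most $(Cm^d)^u$ possible sequences $x_1,\dots,x_u$. Each of them has strictly decreasing prefixes with probability at most $1/u!$. Since $u\ge cm^{2d+1}$, such a path is excluded outside a further event of probability $Cn^de^{-u}$. In particular, there is a.s.\ no infinite descending path. Moreover, for $n'\le n$, the net $N_0$ on $B_{n'}$ is determined by $W$ on $B_{n'+g}$, except with probability $Cn^{2d}\exp(-cg^{1/(2d+2)})$.

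\emph{The other nets.} For $i\ge1$, each point of $N_{i-1}$ has at most $K=K(d)$ others within distance $r_i$. Choose an integer $u$ with $K^u/u!\le1/4$, and then an integer $m$ with $K^uu^2\kappa^m\le1/4$. Give $z\in N_{i-1}$ the label formed by $W'$ at the first $m$ sites of $Q_{z,i-1}$ not used for earlier labels. Such sites exist by \eqref{eq:count} if $r_0$ is large. Given $W$ and the earlier labels, the new labels are i.i.d., with atoms at most $\kappa^m$. Order $N_{i-1}$ by label, and break ties by position.

The labels of $u$ given points are nonincreasing with probability at most $1/u!+u^2\kappa^m$. So a descending path with $tu$ points starts from a given point with conditional probability at most
\[
K^{tu}\,(1/u!+u^2\kappa^m)^t\le2^{-t}.
\]

\emph{Locality.} We may assume that $x=n/r_k$ is large. Put $g_i=2^{i-k}n/8$, $n_k=n/2$ and $n_{i-1}=n_i+g_i$, so that $n_{-1}\le n$. For $i\ge1$, the earlier nets and $W'$ on $B_{n_{i-1}}$ determine $N_i$ on $B_{n_i}$, unless some descending path from $B_n$ has more than $g_i/r_i-C$ points. This has probability at most $C(n/r_i)^d\exp(-cg_i/r_i)$. We have $n/r_i=100^{k-i}x$ and $g_i/r_i=50^{k-i}x/8$, so the sum over $1\le i\le k$ is at most $Ce^{-cx}$. Finally $g_0\ge\sqrt n/8$, because $4^k\le n$. Hence $N_0$ on $B_{n_0}$ is determined by $W$ on $B_n$ except with probability $Ce^{-n^c}$. The lemma follows.
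\end{proof}

We generate the maps by sharing the symbols of $Z$ among the cells, in the spirit of the marker constructions of \cite{KS,BS,HHPR}. Attach each cell of level $k$ to the node $(z,k)$ from whose Voronoi cell it was obtained. Each cell $D$ runs the interval algorithm for $G_D$. We treat the nodes level by level, starting from level $0$. At a node, list the unfinished cells attached to it or to its descendants, by step and then by position. Feed them in turn with the unused symbols of $Z$ in the pool of the node, until all have finished or the pool is exhausted. An unfinished cell resumes at the next level.

\begin{lemma}\label{lem:share}
Suppose that $r_0$ is large enough, and condition on $(W,W')$. All cells finish a.s., and the maps $G_D$ are independent with the prescribed laws. With probability at least $1-e^{-cr_k^d}$, all cells attached at or below a given node of level $k$ finish using only the pool of that node.
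\end{lemma}

\begin{proof}
Each symbol is read at most once, at a site chosen from the symbols read earlier. So the procedure has the same law as the one in which every cell reads from its own independent i.i.d.\ sequence, and uses up one site of the current pool for each symbol. In this version the maps are independent, and so are the numbers $\nu_D$ of symbols that they require. If the node with pool $Q$ leaves a cell unfinished, then all of $Q$ has been used by cells attached at or below it. Thus $\sum\nu_D>|Q|$, where the sum runs over these cells.

By Lemma \ref{lem:size} and \eqref{eq:interval}, there is $\eta>0$, independent of $r_0$, such that $\E\nu_D\le(1-3\eta)|D|$ at step $0$ for all large $r_0$. For a cell of level $i$ and step $j\ge1$, the same two results bound $\nu_D$ stochastically by $C_0r_i^{d-1}\log r_i$ plus a fixed geometric variable. So, for $0<t\le t_0$, where $t_0$ depends only on the law of $Z_0$,
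\[
\E e^{t\nu_D}\le\exp(C_0t\,r_i^{d-1}\log r_i).
\]
By \eqref{eq:count}, the product of these bounds over the cells under the node is at most
\[
\exp\Big(C_0t|Q|\sum_{i\ge0}r_i^{-1}\log r_i\Big)\le e^{t\eta|Q|}
\]
when $r_0$ is large.

Now fix $r_0$. At step $0$ there are finitely many cells up to translation, and each $\nu_D$ has an exponential tail. We can therefore choose $t\in(0,t_0]$ with $\E e^{t\nu_D}\le e^{t(1-2\eta)|D|}$ for all of them. The cells of step $0$ under the node partition $Q$, so
\[
\P\Big(\sum\nu_D>|Q|\Big)\le e^{-t\eta|Q|}\le e^{-cr_k^d}.
\]
Applying this to the ancestors of a given cell shows that it finishes a.s.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:upper}]
Fix $r_0$ as required by Lemmas \ref{lem:size}, \ref{lem:nets} and \ref{lem:share}, and run the sampler with the nets and maps just constructed. All rules are translation equivariant. By Lemma \ref{lem:stop}, we obtain a coding of $\mu$.

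Consider the cells of level at most $k$ in the cone of $0$. They are attached at or below at most $C$ nodes of level $k$. There is a constant $\Lambda$ such that the pools of these nodes lie in $B_{\Lambda r_k}$. We may take $\Lambda$ so large that the restrictions of $N_0,\dots,N_k$ to $B_{\Lambda r_k}$ determine these pools, the cone up to level $k$, and the laws of all maps attached at or below these nodes.

Given $n$, let $k^*$ be the largest $k$ such that $\Lambda r_k\le n/2$ and the nets $N_0,\dots,N_k$ on $B_{n/2}$ are determined by $(W,W')$ on $B_n$. Put $k^*=-1$ if there is no such $k$. By Lemma \ref{lem:nets},
\[
\P(k^*<k)\le C(r_k/n)^{\alpha+1}\qquad\text{for all }k\ge0 ,
\]
the bound being trivial when $\Lambda r_k>n/2$.

Suppose that $k^*=k\ge0$ and $\theta_0\le k$, and that each of the nodes above finishes all its cells within its own pool. Then $X_0$ is determined by the source on $B_n$. Since $k^*$ is a function of $(W,W')$, Lemmas \ref{lem:stop} and \ref{lem:share} give
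\[
\P(R>n\mid W,W')\le Cr_k^{-\alpha}+Ce^{-cr_k^d}\le Cr_k^{-\alpha}\qquad\text{on }\{k^*=k\}.
\]
Therefore
\[
\P(R>n)\le\P(k^*<0)+C\sum_{k:\,r_k\le n}r_k^{-\alpha}\Big(\frac{r_{k+1}}n\Big)^{\alpha+1}\le Cn^{-\alpha}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{theo:lower}}

Let $Y$ be the source. Split $[0,Kr)^d$ into $K^d$ cubes of side $r$. For each of these cubes $Q$, put
\[
S_Q=\sum_{x\in Q}(X_x-\E X_0),\qquad \widetilde S_Q=\E[S_Q\mid Y_{Q+B_r}].
\]
For $x\in Q$, the variable $X_x$ equals its conditional expectation on the event $\{R_x\le r\}$. Hence
\[
\E|S_Q-\widetilde S_Q|\le w\,r^d\,\P(R>r).
\]
The variables $\widetilde S_Q$ are centered, with second moment at most $\E[S_r^2]$. Two of them are independent when the enlarged cubes $Q+B_r$ are disjoint, and each enlarged cube meets at most $5^d$ enlarged cubes, including itself. It follows that
\[
\E\Big[\Big(\sum_Q\widetilde S_Q\Big)^2\Big]\le5^dK^d\,\E[S_r^2].
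\]
The triangle inequality now gives
\[
\E|S_{Kr}|\le(5K)^{d/2}\E[S_r^2]^{1/2}+w(Kr)^d\,\P(R>r).\qquad\square
\]

\subsection{Proof of Theorem \ref{theo:ising}}

Part (1) follows from Theorem \ref{theo:upper} and \eqref{eq:ising}. For part (2), summing the two-point function in \eqref{eq:ising} gives constants $c_1,c_2>0$ with
\[
c_1n^{15/8}\le\E[S_n^2]^{1/2}\le c_2n^{15/8}.
\]
By the inequalities of H\"older and Lebowitz,
\[
\E|S_n|\ge\frac{\E[S_n^2]^{3/2}}{\E[S_n^4]^{1/2}}\ge\frac{c_1}{\sqrt3}\,n^{15/8}.
\]
Theorem \ref{theo:lower}, with $d=w=2$, then yields
\[
\P(R>r)\ge\frac{c_1K^{15/8}/\sqrt3-5c_2K}{2K^2}\;r^{-1/8}.
\]
Fix $K$ so large that the numerator is positive. The resulting constant depends on neither the source nor the coding. \hfill$\square$

\subsection{Proof of Theorem \ref{theo:converse}}

Finitary codings obey exponential large deviation bounds \cite{MaS,BS}. We obtain an explicit bound by comparison with a finitely dependent field, as Gallo and Takahashi \cite{GT} did for chains.

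Let $X$ be the coded field and $m=\E X_0$. Put $\widehat X_x=X_x$ if $R_x\le r$, and $\widehat X_x=\max A$ otherwise. Then $\widehat X_x$ is a function of the source on $B_r(x)$. It satisfies $\widehat X_x\ge X_x$ and $\E\widehat X_x\le m+w\P(R>r)$.

Let $\Gamma=\sum_{x\in B_n}(\widehat X_x-\E\widehat X_x)$. This sum splits into $(2r+1)^d$ sums of independent variables, according to the residue of $x$ modulo $2r+1$. H\"older's inequality and Hoeffding's lemma give
\[
\log\E e^{t\Gamma}\le t^2w^2(2r+1)^d|B_n|/8\qquad(t>0).
\]
Let $E$ be the event that $X=\top$ on the outer boundary of $B_n$. The single-site conditional probabilities are bounded below, so $\P(E)\ge e^{-Cn^{d-1}}$. By Jensen's inequality,
\[
t\,\E[\Gamma\mid E]\le\log\E e^{t\Gamma}-\log\P(E).
\]
Optimizing in $t$, we find $\E[\Gamma\mid E]\le C|B_n|\sqrt{r^d/n}$.

Given $E$, the field on $B_n$ has law $\gamma_{B_n}(\cdot|\top)$. Since $B_n\subset B_{2n}(x)$ for $x\in B_n$, we have $\E[X_x\mid E]\ge\gamma_{B_{2n}}(\sigma_0|\top)$. Averaging over $x\in B_n$ gives
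\[
\gamma_{B_{2n}}(\sigma_0|\top)-m\le w\,\P(R>r)+C\sqrt{r^d/n}.
\]
The same argument with the order reversed bounds $m-\gamma_{B_{2n}}(\sigma_0|\bot)$. Adding the two bounds completes the proof. \hfill$\square$

\end{document}
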